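# Special Lagrangian cycles from Bridgeland stability: Thomas–Yau existence for flat tori in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex torus with a flat Kähler form of integral class. We realise its Fukaya category, through mirror symmetry, as the derived category of a product of Tate curves. We prove that every Bridgeland semistable object is represented by a special Lagrangian integral cycle in $X$. The cycle is a limit, both as a current and as a set, of piecewise linear Lagrangian representatives of the object. For these manifolds, this is the existence half of the Thomas–Yau–Joyce conjecture in its measure-theoretic form. It holds in every dimension and for every flat complex structure.

## 1. Introduction

### 1.1 The problem and previous results

Thomas and Yau [Th, TY] conjectured that the existence of special Lagrangians is governed by stability. In Joyce's formulation [Jo1], the Fukaya category of a Calabi–Yau manifold has a Bridgeland stability condition with central charge $\int\Omega$. Each semistable object should be represented by a possibly singular special Lagrangian. An arbitrary object should deform to the union of the special Lagrangians of its Harder–Narasimhan (HN) factors.

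Yang Li's quantitative uniqueness theorem [YL1] controls almost special representatives of an object, provided a smooth special Lagrangian limit exists. The underlying problem is existence. Li [YL2] formulates it as finding a special Lagrangian integral current in the closure of the representatives of a semistable class.

The main existence results so far are these.

- Haiden, Katzarkov and Kontsevich treated complex dimension one [HKK].
- In dimension two, hyperkähler rotation turns special Lagrangians into holomorphic curves. Lotay and Oliveira proved the circle-invariant conjecture in Gibbons–Hawking spaces [LO]. Stoppa proved a result for certain Lagrangian spheres in K3 surfaces [St].
- In higher dimensions there are cases with symmetry [TY], Fan's noncompact examples of product type [Fa], and gluing constructions near degenerate configurations, such as [Jo2, CLL].

To my knowledge, there was no compact Calabi–Yau manifold of dimension at least three on which every stable object was known to have a special Lagrangian representative, even in homology. We prove this for all polarised abelian varieties with their flat metrics.

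### 1.2 Results

Throughout, $n\ge2$. Fix positive integers $d_1,\dots,d_n$ and put
$$X=(\mathbb R^n_x/\Gamma_0)\times(\mathbb R^n_y/\mathbb Z^n),\qquad \Gamma_0=\bigoplus_j d_j\mathbb Z,\qquad \omega=\sum_j dx_j\wedge dy_j .$$
For a complex symmetric matrix $S$, set
$$\Theta_S=\bigwedge_{j=1}^n\Big(dy_j+\sum_kS_{jk}\,dx_k\Big).$$
For $\tau=B+iH$ in the Siegel upper half space $\mathfrak H_n$, the form $\Omega_\tau=\Theta_{-\tau}$ is a holomorphic volume form for a flat Kähler structure with Kähler form $\omega$. Every polarised complex abelian variety arises in this way.

The mirror of $X$ is the product of Tate curves
$$A=\prod_j\mathbb G_m/q^{d_j\mathbb Z}\qquad\text{over}\qquad K=\bigcup_d\mathbb C((q^{1/d})).$$
Over the Novikov field, homological mirror symmetry identifies $D^b(A)$ with the split-closed derived Fukaya category of $X$; see [Fu, AS, Ab]. We work with $D^b(A)$, and no Floer theory enters the proofs.

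A rational symmetric matrix $S$ defines a class in $NS(A)_{\mathbb Q}$, mirror to the Lagrangian $y=Sx$. Each $E\in D^b(A)$ has a *mirror class* $[E]\in H_n(X,\mathbb Z)$. It annihilates all multiples of $\omega$ and satisfies
$$\int_{[E]}\Theta_S=\int_A\operatorname{ch}(E)\,e^S\quad\text{for all }S.\tag{1}$$
These conditions determine $[E]$, because the $\Theta_S$ span the primitive constant $n$-forms. Its existence is reproved in Corollary 2.5. The central charge is
$$Z_\tau(E)=\int_{[E]}\Omega_\tau=\int_Ae^{-\tau}\operatorname{ch}(E).$$
We measure phases in radians, so the shift $[1]$ adds $\pi$. A *numerical* stability condition is one with the support property on some quotient of the numerical Grothendieck group.

Let $\Omega$ be a constant complex $n$-form. An integral $n$-cycle is *$\Omega$-special of phase $\phi$* if almost every oriented tangent plane is Lagrangian and $e^{-i\phi}\Omega$ is real and positive on it. For $\Omega=\Omega_\tau$ these are the special Lagrangian cycles of Harvey and Lawson [HL]. They minimise mass, so they are smooth outside a closed set of codimension at least two [Al].

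Our representatives of an object are its *models*, defined in §2. A model $\mathcal E$ of $E$ is an extension of $E$ over a toric degeneration of $A$ associated with a grid in $X$. It has two geometric invariants:

- a characteristic cycle $CC(\mathcal E)$, which is a piecewise linear Lagrangian integral cycle in $X$;
- a microsupport $\Sigma(\mathcal E)$, which is the set of grid points where $\mathcal E$ is locally nonzero. It is defined by dimensions of Ext groups, so it allows no cancellation.

In the language of the coherent–constructible correspondence [FLTZ], models are branes on piecewise linear Lagrangians.

**Theorem A.** *Let $\tau\in\mathfrak H_n$. There is a unique numerical stability condition $\sigma_\tau$ on $D^b(A)$ with central charge $Z_\tau$ for which skyscraper sheaves have phase $0$. To every $\sigma_\tau$-stable object $E$ of phase $\phi$ one can attach a special Lagrangian integral cycle $T_E$ of phase $\phi$ in $(X,\omega,\Omega_\tau)$, so that the following hold.*

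1. *The homology class of $T_E$ is $[E]$.*
2. *Let $E\neq0$ be any object, and let $E_1,\dots,E_r$ be the Jordan–Hölder factors of its HN factors. Then $E$ has models $\mathcal E_\nu$, on grids of mesh tending to zero, such that*
$$CC(\mathcal E_\nu)\to\sum_iT_{E_i}\ \text{ in the flat norm},\qquad \Sigma(\mathcal E_\nu)\to\bigcup_i\operatorname{spt}T_{E_i}\ \text{ in the Hausdorff metric}.$$
3. *If $E$ and $F$ are stable, of any phases, and $\operatorname{Ext}^*(E,F)\ne0$, then the supports of $T_E$ and $T_F$ meet.*

*In particular, every semistable object has representatives converging to a special Lagrangian cycle in its class.*

For $\tau$ a rational complex multiple of the product polarisation, $\sigma_\tau$ is Liu's stability condition [Liu, LMP+]. The family over $\mathfrak H_n$ was predicted by Kontsevich and Polishchuk; see [Ha, Po2]. The main new content of Theorem A is the cycles $T_E$.

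**Corollary B.**

(a) *If $E$ is $\sigma_\tau$-semistable, the least mass of a real cycle in the class $[E]$ is $|Z_\tau(E)|/\sqrt{\det H}$. It is attained by an integral Lagrangian cycle.*

(b) *If $E$ is semistable of phase $\phi$, then $\int_{[E]}\eta\ge0$ for every constant real $n$-form $\eta$ that is nonnegative on special Lagrangian planes of phase $\phi$.*

(c) *If $E_1,E_2$ are stable of phases $\phi_1<\phi_2$ and $\operatorname{Ext}^1(E_2,E_1)\neq0$, then $T_{E_1}+T_{E_2}$ is homologous to a sum of special Lagrangian cycles with phases in $(\phi_1,\phi_2)$.*

Part (b) gives explicit Bogomolov–Gieseker type inequalities in every dimension. Part (c) is a connected sum theorem that requires no smoothness, no transversality and no smallness of $\phi_2-\phi_1$.

The existence of a special Lagrangian cycle in each semistable class also holds over the Novikov field. That field and $K$ are algebraically closed of the same uncountable cardinality. They are therefore isomorphic over a countable field of definition of $A$ and its divisor classes.

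I do not prove the converse, that every special Lagrangian brane is semistable. Nor do I prove that $T_E$ is independent of the choices made, or anything about mean curvature flow.

### 1.3 Method

We solve a discrete problem exactly and then take a scaling limit. On each grid, semistable reduction gives a model of $E$ whose special fibre is semistable. That fibre is a complex of bounded length, built from objects that interact only at bounded distance in grid units. Hence the part lying in any region is a direct summand up to a boundary error.

A summand of a semistable object has the same phase. So every region has almost the phase of $E$, and its central charge bounds its size. This gives a mass bound, and in the limit it gives the special Lagrangian equation.

The main external inputs are recent algebraic results, stated in §3.1. They are Chunyi Li's stability conditions [CL], their extension to families with a mass–Hom bound [LLL+], and a uniqueness theorem [LMP+]. The view of semistable reduction as a non-archimedean canonical metric comes from the programme of Haiden, Katzarkov, Kontsevich and Pandit [HKKP]. The isoperimetric argument for convergence of supports adapts [YL1, §2.3], where it is credited to Neves.

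## 2. Models and their characteristic cycles

All functors are derived. Standard facts about toric varieties can be found in [CLS].

### 2.1 Grids and models

Triangulate $\mathbb R^n$ by the hyperplanes $x_i\in\mathbb Z$ and $x_i-x_j\in\mathbb Z$. This triangulation is unimodular and $\mathbb Z^n$-invariant. Let $R=\mathbb C[[s]]$. Let $\mathcal Y_\infty$ be the toric $R$-scheme with one chart
$$\operatorname{Spec}R\big[s^kt^m:\ \langle m,x\rangle\le k\text{ for all }x\in\rho\big]$$
for each simplex $\rho$.

This scheme is regular, and its special fibre is a reduced normal crossings divisor. Its closed strata $D_\rho$ are smooth projective toric varieties of dimension $n-\dim\rho$. The torus $\mathbb T=(\mathbb C^*)^n$ acts and commutes with the translations by $\mathbb Z^n$. These translations identify all components $D_v$, $v\in\mathbb Z^n$, with the permutohedral variety $D$.

A function $\varphi:\mathbb Z^n\to\mathbb Z$, extended linearly over simplices, defines an equivariant line bundle $\mathcal O(\varphi)$. Over the chart of $\rho$ it is spanned by the monomials with $\langle m,x\rangle-k\le\varphi(x)$ on $\rho$. We write $F\langle m\rangle$ for the twist of $F$ by the character $m$, so that $\mathcal O(\varphi)\langle m\rangle=\mathcal O(\varphi+m)$.

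Let $\Gamma\subset3\mathbb Z^n$ have finite index. Mumford's construction [Mu] algebraises the quotient by $\Gamma$ of the formal completion of $\mathcal Y_\infty$. The result is a regular flat projective $R$-scheme $\mathcal Y_\Gamma$ with generic fibre $\mathbb G_m^n/s^\Gamma$. Put
$$\mathcal Y=\mathcal Y_{3\mathbb Z^n},$$
and let $\mathcal Y_0$ be its special fibre. The map $p:\mathcal Y_\Gamma\to\mathcal Y$ is a finite abelian étale cover.

For an integral symmetric matrix $S$, let $\psi_S$ interpolate the function $\frac12(x^{\mathsf T}Sx-\sum_iS_{ii}x_i)$ on $\mathbb Z^n$. Then $\mathcal O(\psi_S)$ descends to a line bundle $\mathcal L_S$ on $\mathcal Y$. It is ample when $S$ lies in the open cone
$$\mathcal C=\Big\{\sum_ia_ix_i^2+\sum_{i<j}a_{ij}(x_i-x_j)^2:\ a_i,a_{ij}>0\Big\},$$
since $\psi_S$ is then strictly convex across every wall.

A **grid** is a pair $(g,\hbar)$ with $g\in GL_n(\mathbb Q)$, $\det g>0$ and $\hbar^{-1}\in\mathbb N$, such that
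$$\Gamma:=g^{-1}\Gamma_0\subset3\mathbb Z^n,\qquad M:=\hbar^{-1}g^{\mathsf T}\mathbb Z^n\subset\mathbb Z^n.$$
The *grid coordinates* $(g^{-1}x,\hbar^{-1}g^{\mathsf T}y)$ identify $X$ with $\mathbb R^{2n}/(\Gamma\times M)$, and $\omega$ with $\hbar$ times the standard form. The integer points $z=(v,m)$ of this torus are the *sites*. The *mesh* is the diameter in $X$ of a unit cube. The *$N$th refinement* is the grid $(g/N,\hbar/N^2)$, whose coordinates are $N$ times those of $(g,\hbar)$.

Put $s=q^\hbar$ and $\mu=\operatorname{Hom}(\mathbb Z^n/M,\mathbb C^*)\subset\mathbb T$. The finite group $\mu$ acts freely on the generic fibre of $\mathcal Y_\Gamma$, and the quotient over $K$ is $A$.

A **model** of $E\in D^b(A)$ is an equivariant complex $\mathcal E\in D^b_\mu(\mathcal Y_\Gamma)$ whose generic fibre gives $E$ over $K$. Every object defined over $\mathbb C((s))$ has a model. We write $\mathcal E/s$ for the cone of $s:\mathcal E\to\mathcal E$. An object is *torsion* if it is supported on the special fibre.

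Write $\Theta'_S$ for the expression $\Theta_S$ formed in grid coordinates. A matrix $S$ in the original coordinates corresponds to $S'=\hbar^{-1}g^{\mathsf T}Sg$, and
$$\Theta'_{S'}=|\mu|\,\Theta_S.\tag{2}$$
If $S'$ is integral, then on the generic fibre the class of $p^*\mathcal L_{S'}$ is the pullback of $S\in NS(A)_{\mathbb Q}$.

Let $U:D^b_\mu(\mathcal Y_\Gamma)\to D^b(\mathcal Y)$ forget the $\mu$-action and apply $p_*$. It has the two-sided adjoint $I(F)=\bigoplus_{u\in\mu}u^*p^*F$. Since $p$ is étale and we can average over $\mu$, the identity functor is a direct summand of $IU$.

In §§2–4, distances and masses of chains are measured in grid coordinates.

### 2.2 Local structure

The variety $D$ is an iterated equivariant blow-up of $\mathbb P^n$ along smaller permutohedral varieties. By Orlov's blow-up formula [Or], it has a full exceptional collection $P_1,\dots,P_l$ of $\mathbb T$-equivariant objects. Let $P_i^\vee$ be the dual collection, obtained by equivariant mutations.

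Evaluation maps are equivariant. So for any closed subgroup of $\mathbb T$, every equivariant complex $F$ on $D$ has an equivariant filtration with factors $\operatorname{RHom}(P_i^\vee,F)\otimes P_i$.

Let $i_v:D_v\to\mathcal Y_\Gamma$ be the inclusion. For a site $z=(v,m)$ and a model $\mathcal E$, define
$$Q_z=\bigoplus_i i_{v*}P_i\langle m\rangle,\qquad V_{\mathcal E}(z)=\dim_{\mathbb C}\operatorname{Ext}^*_\mu(Q_z,\mathcal E),\qquad \Sigma(\mathcal E)=\{z:V_{\mathcal E}(z)\ne0\}.$$
Since $s$ acts as zero on $Q_z$,
$$\dim\operatorname{Ext}^*_\mu(Q_z,\mathcal E/s)=2V_{\mathcal E}(z).\tag{3}$$

Number the components of $\mathcal Y_0$ as $D^1,\dots,D^{3^n}$. A vertex $v$ has *colour* $j$ if $D_v$ lies over $D^j$. The sheaf $\mathcal O_{\mathcal Y_0}$ has an equivariant filtration with factors
$$L_j=\mathcal O_{D^j}(-D^1-\dots-D^{j-1}).\tag{4}$$

**Lemma 2.1.** *There are constants $\ell,c_0,C$, depending only on $n$, with the following properties.*

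(a) *$\operatorname{Ext}^*_\mu(Q_z,Q_{z'})=0$ if $\operatorname{dist}(z,z')>c_0$.*

(b) *For every model $\mathcal E$, there is a filtration $0=F_0\to\dots\to F_\ell=\mathcal E/s$ with*
$$\operatorname{Cone}(F_{\alpha-1}\to F_\alpha)=\bigoplus_zW_{\alpha,z}\otimes Q_{\alpha,z}.$$
*Here $Q_{\alpha,z}$ is one of the $l$ summands of $Q_z$, and the graded vector spaces $W_{\alpha,z}$ satisfy*
$$w(z):=\sum_\alpha\dim W_{\alpha,z}\le C\sum_{\operatorname{dist}(z,z')\le c_0}V_{\mathcal E}(z').\tag{5}$$

*Proof.* (a) The supports are disjoint unless $v$ and $v'$ are equal or adjacent. In that case the non-equivariant Ext groups can be computed on $\mathcal Y_\infty$. Before twisting by $m$ and $m'$, they form one of finitely many finite-dimensional representations of $\mathbb T$. So they have $\mu$-invariants only if $m-m'$ lies within bounded distance of $M$.

(b) Pull back the filtration (4) and tensor it with $\mathcal E$. The factor of colour $j$ is $\bigoplus_vi_{v*}(i_v^*\mathcal E\otimes L_j)$, summed over vertices of that colour. Refine it using the exceptional collection. For $\alpha=(j,i)$ and $z=(v,m)$ with $v$ of colour $j$, we get
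$$Q_{\alpha,z}=i_{v*}P_i\langle m\rangle,\qquad W_{\alpha,z}=\operatorname{Ext}^*_\mu\big(P_i^\vee\langle m\rangle,\ i_v^*\mathcal E\otimes L_j\big).$$
For other colours put $W_{\alpha,z}=0$.

We have $i_v^!\mathcal E=i_v^*\mathcal E\otimes\mathcal O(D_v)[-1]$. Each of the finitely many objects $P_i^\vee\otimes L_j^{-1}\otimes\mathcal O(D_v)$ of $D^b_{\mathbb T}(D)$ is a finite iterated extension of shifts of objects $P_{i'}\langle m'\rangle$. Adjunction between $i_{v*}$ and $i_v^!$ now gives (5). ∎

**Corollary 2.2.** *Let $\mathcal E,\mathcal F$ be models of $E,F$ on the same grid. If $\operatorname{dist}(\Sigma(\mathcal E),\Sigma(\mathcal F))>c_0$, then $\operatorname{Ext}^*(E,F)=0$.*

*Proof.* By (5), $\mathcal E/s$ is built from objects $Q_{\alpha,z}$ with $z\notin\Sigma(\mathcal F)$. Hence $\operatorname{Ext}^*_\mu(\mathcal E/s,\mathcal F)=0$. So $s$ acts invertibly on the finitely generated $R$-module $\operatorname{Ext}^*_\mu(\mathcal E,\mathcal F)$, which must vanish. ∎

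### 2.3 The characteristic cycle

Let $\rho^*$ be the dual cell of $\rho$ in the barycentric subdivision. Orient the dual cells invariantly under translation, with the standard orientations in dimensions $0$ and $n$. Write $\partial\rho^*=\sum[\rho:\rho']\,\rho'^*$. Using equivariant Grothendieck groups, define a complex
$$\mathcal K_j=\bigoplus_{\dim\rho=n-j}K^{\mathbb T}(D_\rho),\qquad \partial e=\sum_{\rho'}[\rho:\rho']\,e|_{D_{\rho'}}\quad\text{for }e\in K^{\mathbb T}(D_\rho).$$
The group $\mathbb Z^{2n}$ acts by translations and character twists.

Each $K^{\mathbb T}(D_\rho)$ is a finitely generated free module over the representation ring, and $K^\mu(D_\rho)$ is its group of $M$-coinvariants [CG, §5.5]. Thus $\mathcal K$ is a complex of finitely generated free $\mathbb Z[\mathbb Z^{2n}]$-modules, augmented by the rank. Moreover $K^{\mathbb T}(D_\rho)$ is generated by equivariant line bundles. By Koszul resolutions, sufficiently ample ones already generate it.

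Let $\rho^\perp\subset\mathbb R^n_y$ be the annihilator of the tangent space of $\rho$. The set
$$\Lambda=\bigcup_\rho\rho\times(\mathbb Z^n+\rho^\perp)\subset\mathbb R^{2n}$$
is a Lagrangian polyhedron, a periodic version of the skeleton in [FLTZ]. For a convex function $\varphi$, let $\nabla\varphi(x)$ be its set of subgradients at $x$.

**Lemma 2.3.** *There is a $\mathbb Z^{2n}$-equivariant, augmentation-preserving chain map $\Phi$ from $\mathcal K$ to the compact integral polyhedral chains in $\Lambda$, with the following property. If $\mathcal O(\varphi)$ is ample on $D_v$, then the projection of $\Phi(\mathcal O(\varphi)|_{D_v})$ to $\mathbb R^n_y$ is the polytope $\nabla\varphi(v)$ with multiplicity $+1$.*

*Proof.* For $\rho$ of codimension $j$, put
$$\Lambda_\rho=\bigcup_{\rho'\supset\rho}(\rho^*\cap\rho')\times(\mathbb Z^n+\rho'^\perp).$$
This polyhedron has dimension $j$.

For $j\ge1$ it carries no nonzero compact $j$-cycle. To see this, take $\rho'$ of largest dimension whose stratum occurs in such a cycle. The multiplicity is locally constant on that stratum over the interior of $\rho^*\cap\rho'$. If $\dim\rho'<n$, this contradicts compactness. If $\dim\rho'=n$, the cycle contains a cell $(\rho^*\cap\rho')\times\{m\}$, which has a free face over $\partial\rho^*$.

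We define $\Phi$ by induction on $j$. For $j=0$, send the character $m$ to the point $(\rho^*,m)$. For $j\geq1$, let $\Phi(e)$ be the $j$-chain in $\Lambda_\rho$ with boundary $\Phi(\partial e)$. It is unique if it exists, so it is additive and equivariant.

It suffices to prove existence when $e$ is an ample line bundle, given by a convex function $\varphi$ on the star of $\rho$. We prove at the same time that $\Phi(e)$ lies in
$$\{(x,y):x\in\rho^*,\ y\in\nabla\varphi(x)\}\subset\Lambda_\rho.$$
This compact polyhedron maps onto the cell $\rho^*$ with convex fibres, so it is acyclic. By induction it contains the cycle $\Phi(\partial e)$, which has degree zero if $j=1$. Hence that cycle bounds there. The same induction shows that $\Phi(e)$ projects to the chain $\rho^*$ in $\mathbb R^n_x$.

Now take $\rho=v$. The projection of $\Phi(e)$ to $\mathbb R^n_y$ lies in $\nabla\varphi(v)$. Let $y_0$ be an interior point of this polytope. On $\partial\Phi(e)$ we have
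$$\langle y-y_0,x-v\rangle=\varphi(x)-\varphi(v)-\langle y_0,x-v\rangle>0.$$
So the maps $y-y_0$ and $x-v$ are homotopic there through nonvanishing maps. The second has degree one, and therefore so does the first. ∎

Put $G=3\mathbb Z^n\times\mathbb Z^n$, and write $\mathcal K/G$ for the coinvariants. For an integral symmetric matrix $S$, define $\chi_S:\mathcal K_n/G\to\mathbb Z$ by
$$\chi_S(e)=\chi\big(D_v,\ e\otimes L_j\otimes\mathcal O(\psi_S)\big)\qquad\text{for }e\in K^{\mathbb T}(D_v),\ v\text{ of colour }j.$$
Here $\chi$ is the non-equivariant Euler characteristic.

**Proposition 2.4.** *If $e\in\mathcal K_n/G$ is a cycle, then $\chi_S(e)=\int_{\Phi(e)}\Theta'_S$.*

*Proof.* First let $S=0$. A cycle is a family of classes $e_v$ on the components of $\mathcal Y_0$ that agree on intersections. So it has a well-defined restriction $e_\rho$ to each stratum. Each simplex has a unique vertex of largest colour. The Koszul resolutions of the strata therefore give
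$$\chi_0(e)=\sum_{\rho\bmod3\mathbb Z^n}(-1)^{\dim\rho}\chi(D_\rho,e_\rho).$$
Choose a small generic $\xi\in\mathbb R^n_y$. Each simplex also has a unique vertex minimising $\xi$. The same computation gives
$$\chi_0(e)=\sum_{v\bmod3\mathbb Z^n}\chi(D_v,e_v\otimes L_\xi),\qquad L_\xi=\mathcal O_{D_v}\Big(-\sum_{\langle\xi,v'-v\rangle>0}D_{v'}\Big),$$
where $v'$ runs over the neighbours of $v$.

We claim that for every $b\in K^{\mathbb T}(D_v)$, the number $\chi(D_v,b\otimes L_\xi)$ is the total multiplicity of the projection of $\Phi(b)$ to $\mathbb R^n_y$ at the points of $\xi+\mathbb Z^n$. It suffices to check this for a sufficiently ample $b=\mathcal O(\varphi)$. Then higher cohomology vanishes. The sections are indexed by the $m\in\mathbb Z^n$ satisfying
$$\langle m,v'-v\rangle\le\varphi(v')-\varphi(v)\quad\text{for all neighbours }v',$$
with strict inequality when $\langle\xi,v'-v\rangle>0$. This says exactly that $m+\xi\in\nabla\varphi(v)$, so the claim follows from Lemma 2.3.

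Summing over $v$ shows that $\chi_0(e)$ is the degree of the cycle $\Phi(e)$ over $\mathbb R^n_y/\mathbb Z^n$. That degree is $\int_{\Phi(e)}\Theta'_0$.

For general $S$, let $\mathrm{sh}(x,y)=(x,y+Sx)$. Tensoring with $\mathcal O(\psi_S)$ is an automorphism of $\mathcal K$. It intertwines the action of $\gamma\in G$ with that of $\mathrm{sh}(\gamma)$. Hence $\Phi$ and
$$e\mapsto\mathrm{sh}^{-1}_*\Phi(e\otimes\mathcal O(\psi_S))$$
are two $G$-equivariant, augmentation-preserving chain maps from $\mathcal K$ to the polyhedral chains of $\mathbb R^{2n}$. The source is free over $\mathbb Z[G]$ and the target is a resolution of $\mathbb Z$. So the two maps are equivariantly homotopic. Applying the case $S=0$ to $e\otimes\mathcal O(\psi_S)$ gives
$$\chi_S(e)=\int_{\mathrm{sh}_*\Phi(e)}\Theta'_0=\int_{\Phi(e)}\Theta'_S.\qquad∎$$

For a model $\mathcal E$, the element
$$e(\mathcal E)=\sum_v[i_v^*\mathcal E]\in\mathcal K_n/(\Gamma\times M)$$
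is a cycle. We define
$$CC(\mathcal E)=\Phi(e(\mathcal E)).$$
This is an integral Lagrangian cycle in $X$, and it is additive in exact triangles.

**Corollary 2.5.** *The homology class of $CC(\mathcal E)$ satisfies* (1)*. Thus it equals $[E]$.*

*Proof.* Let $S'$ be integral. By (4), $\chi_{S'}(e(\mathcal E))$ is the Euler characteristic of $U\mathcal E\otimes\mathcal L_{S'}$ on the special fibre. This equals the Euler characteristic on the generic fibre, which is $|\mu|\int_A\operatorname{ch}(E)e^S$. Now use Proposition 2.4 and (2). Both sides of (1) are polynomial in $S$, so (1) holds for all $S$. ∎

## 3. Semistable models

### 3.1 Quoted results

The *mass* $\mathfrak m(F)$ of an object is the sum of $|Z|$ over its HN factors.

**Theorem 3.1** ([CL], [LLL+]). *Let $\iota:\mathcal Y\to\mathbb P^r_R$ be a closed embedding and $h$ the hyperplane class. For arbitrarily large $a>0$ there is a stability condition on $D^b(\mathcal Y)$ over $\operatorname{Spec}R$, in the sense of* [BLM+]*, whose central charge on each fibre is*
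$$Z(F)=\int_{\mathbb P^r}e^{-iah}\operatorname{ch}(\iota_*F).$$
*For every perfect complex $P$ on $\mathcal Y_0$ there is a constant $C_P$ such that*
$$\dim\operatorname{Hom}(P,F)\le C_P\,\mathfrak m(F)\quad\text{for all }F\in D^b(\mathcal Y_0).\tag{6}$$

This is the restriction to the family $\mathcal Y$ of Chunyi Li's stability condition on projective space. We have removed the customary minus sign by a shift. The bound (6) is [LLL+, Theorem 7.5]; see also [Ch, Proposition 3.4].

We use the following properties of a stability condition over $\operatorname{Spec}R$. They are part of the definition and basic theory in [BLM+, §§6, 13–21].

- **(S1)** Each fibre, and each extension of a fibre to a larger field, carries a stability condition with charge $Z$. Field extension preserves and reflects semistability. Being semistable of phase $\phi$ is an open condition in algebraic families.
- **(S2)** There is a slicing $\mathcal P$ of $D^b(\mathcal Y)$, the *HN structure*. Restriction to the generic fibre sends $\mathcal P(\phi)$ to semistable objects of phase $\phi$, or to zero. On torsion objects, $\mathcal P$ is a stability condition with charge $Z$. The torsion objects of $\mathcal P(\phi)$ are the iterated extensions of pushforwards of semistable objects of phase $\phi$ on $\mathcal Y_0$.
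- **(S3)** Every object of the heart $\mathcal P(\phi-\pi,\phi]$ has a maximal torsion subobject [BLM+, Theorem 17.1]. Thus the kernels of the powers of $s$ stabilise.

In this heart, quotients of objects of $\mathcal P(\phi)$ lie in $\mathcal P(\phi)$. Let $F'$ be the quotient of $F\in\mathcal P(\phi)$ by its maximal torsion subobject. Then $s$ is injective on $F'$, so
$$F'\in\mathcal P(\phi)\quad\text{and}\quad F'/s\in\mathcal P(\phi).\tag{7}$$

**Theorem 3.2** ([FLZ], [LMP+, Theorem 1.1]). *Consider numerical stability conditions on a product of elliptic curves over an algebraically closed field. In each of them, all skyscraper sheaves are stable of the same phase. Two of them with the same central charge and the same phase of skyscraper sheaves are equal.*

The lattices for the two support properties need not agree, since both can be replaced by the image of the central charge [LMP+, §2.1].

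### 3.2 Admissible stability conditions

Fix integral symmetric matrices $H_0,B_0$ with $\mathcal L_{H_0}$ very ample. Apply Theorem 3.1 to the embedding by $\mathcal L_{H_0}$, for some value of $a$, and tensor the resulting stability condition by $\mathcal L_{B_0}$. We keep the notation $Z,\mathcal P$. After an even shift, skyscraper sheaves on the generic fibre have phase $0$.

Let $\operatorname{td}(h)=(h/(1-e^{-h}))^{r+1}$. Define $\lambda_0,\dots,\lambda_n\in\mathbb C$ by requiring
$$\sum_k\lambda_kf(k)=\big(\operatorname{td}(d/du)^{-1}f\big)(-ia)$$
for all polynomials $f(u)$ of degree at most $n$. Riemann–Roch on $\mathbb P^r$ gives the first formula below, and the second is a definition:
$$Z(F)=\sum_k\lambda_k\,\chi(F\otimes\mathcal L_{kH_0-B_0}),\qquad\Omega'=\sum_k\lambda_k\,\Theta'_{kH_0-B_0}.\tag{8}$$

The connected group $\mathcal G=\mathbb T\times\operatorname{Hom}(3\mathbb Z^n,\mathbb C^*)$ acts on $D^b(\mathcal Y)$, by pullback and by tensoring with flat line bundles.

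**Lemma 3.3.** *The group $\mathcal G$ preserves $\mathcal P$. The stability condition on the geometric generic fibre is invariant under translations and $\operatorname{Pic}^0$.*

*Proof.* Compare [Po1, Theorem 3.5.1]. Let $F\in D^b(\mathcal Y_0)$ be semistable of phase $\phi$, let $u_0\in\mathcal G$, and let $F_i$ be the HN factors of $u_0F$. By (S1), for general $u\in\mathcal G$ the objects $uF_i$ and $uu_0F$ are semistable, with the phases of $F_i$ and $F$ respectively. Uniqueness of HN filtrations forces $u_0F$ to be semistable of phase $\phi$. The same argument applies on the geometric generic fibre.

By (S2), $\mathcal G$ preserves the slicing on torsion objects. Every nonzero $F\in\mathcal P(\psi)$ has a nonzero torsion quotient in $\mathcal P(\psi)$. Indeed, either $F$ is torsion, or the object $F'/s$ in (7) is nonzero by Nakayama's lemma. Applying this to last HN factors shows that $\mathcal P(>\phi)$ consists exactly of the objects with no nonzero map to a torsion object of $\mathcal P(\le\phi)$. So $\mathcal P$ is determined by its torsion part, and is invariant. ∎

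Now fix a grid. The functor $UI$ is a finite direct sum of elements of $\mathcal G$, so it preserves each $\mathcal P(\phi)$. It follows, as in [Po1], that the categories $U^{-1}\mathcal P(\phi)$ form a slicing of $D^b_\mu(\mathcal Y_\Gamma)$. The required Hom groups vanish because $U$ is faithful. Applying $I$ to the HN filtration of $U\mathcal E$ gives an HN filtration of $IU\mathcal E$, and HN filtrations pass to direct summands.

The same construction over $K$ gives a numerical stability condition $\sigma$ on $D^b(A)$, in which $E$ is semistable exactly when $UE$ is. We normalise its central charge as
$$Z_\sigma(E)=|\mu|^{-1}Z(UE)=\int_{[E]}\Omega,\qquad\Omega:=|\mu|^{-1}\Omega'.$$
We call such a $\sigma$ **admissible**, with form $\Omega$.

**Lemma 3.4.** *Replacing the grid by a refinement, while keeping $H_0,B_0,a$, changes neither $\Omega$ nor $\sigma$.*

*Proof.* Under the $N$th refinement, both $|\mu|$ and the form $\Omega'$ on $X$ are multiplied by $N^n$. So $\Omega$ and $Z_\sigma$ are unchanged. Skyscraper sheaves still have phase $0$, because $U$ sends them to sums of skyscraper sheaves. Apply Theorem 3.2. ∎

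Thus a single stability condition on the single scheme $\mathcal Y$ governs all refinements. This is why the constants below do not depend on $N$.

**Lemma 3.5.** *For every $\tau\in\mathfrak H_n$ there are admissible stability conditions whose forms converge to $\Omega_\tau$.*

*Proof.* By density we may assume that $H=\operatorname{Im}\tau$ is rational. Since $\mathcal C$ is open, there is $g\in GL_n(\mathbb Q)$ with $\det g>0$ and $g^{\mathsf T}Hg\in\mathcal C$. After dividing $g$ by an integer, we have $g^{-1}\Gamma_0\subset3\mathbb Z^n$. Choose $\kappa\in\mathbb N$ so that $H_0=\kappa g^{\mathsf T}Hg$ is integral and $\mathcal L_{H_0}$ is very ample.

The pair $(g,\hbar)$ is a grid whenever $\hbar^{-1}$ is divisible by a certain fixed integer. Let $a\to\infty$. Choose such $\hbar$ with $\kappa\hbar a\to1$, and choose $B_0$ so that $B_1=\hbar g^{-\mathsf T}B_0g^{-1}$ tends to $B$. By (2) and (8),
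$$\Omega=\operatorname{td}\Big(\kappa\hbar\frac d{du}\Big)^{-1}\Theta_{uH-B_1}\Big|_{u=-i\kappa\hbar a}\longrightarrow\Theta_{-iH-B}=\Omega_\tau.\qquad∎$$

**Lemma 3.6.** *Let $E$ be $\sigma$-semistable of phase $\phi$ and defined over $\mathbb C((s))$. Then $E$ has a model $\mathcal E$ with $U(\mathcal E/s)\in\mathcal P(\phi)$.*

*Proof.* Take any model and its HN filtration for $U^{-1}\mathcal P$. On the generic fibre this becomes the HN filtration of $E$. So the factor of phase $\phi$ is itself a model of $E$. The kernels of the powers of $s$ on this factor stabilise, by (S3) and because $U$ is exact and faithful on hearts. Divide by the largest kernel and apply (7). ∎

We call such an $\mathcal E$ a **semistable model**. A given $E$ is defined over some $\mathbb C((q^{1/d}))$. So if it is semistable, it has a semistable model on the $N$th refinement whenever $d\mid N$.

## 4. Semistability is local

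For a torsion object $F\in D^b_\mu(\mathcal Y_\Gamma)$, write $Z(F)=Z(UF)$ and $\mathfrak m(F)=\mathfrak m(UF)$. In this section, constants $C$ depend on $n$ and on the chosen stability condition on $\mathcal Y$. They do not depend on the grid or the model.

**Lemma 4.1.** *Mass is subadditive in exact triangles. Moreover, let $F'\to F\to F''$ be an exact triangle of torsion objects with $F$ semistable of phase $\phi$. If the connecting map $F''[-1]\to F'$ factors through a torsion object $J$, then*
$$\big|e^{-i\phi}Z(F')-\mathfrak m(F')\big|\le3\,\mathfrak m(J).$$

The first assertion is due to Ikeda [Ik].

*Proof.* We apply $U$ and assume $\phi=0$. Let $\mathcal H_\theta$ be the cohomology functor with values in the heart $\mathcal P(\theta,\theta+\pi]$. For a torsion object $Y$ with HN factors $Y_i$ of phases $\psi_i$, put
$$r_\theta(Y)=\operatorname{Im}\big(e^{-i\theta}Z(\mathcal H_\theta Y)\big)=\sum_{\theta<\psi_i\le\theta+\pi}|Z(Y_i)|\sin(\psi_i-\theta).$$
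The function $\operatorname{Im}(e^{-i\theta}Z)$ is additive and nonnegative on the heart. So $r_\theta$ is subadditive in triangles. Since $\int_{\mathbb R}r_\theta\,d\theta=2\mathfrak m$, mass is subadditive too.

In the exact sequence $\mathcal H_\theta(F''[-1])\to\mathcal H_\theta F'\to\mathcal H_\theta F$, the first map factors through $\mathcal H_\theta J$. Also $r_\theta(F)=0$ for $\theta\notin(-\pi,0)$. Hence
$$r_\theta(F')\le r_\theta(J)\qquad\text{for }\theta\notin(-\pi,0).$$
Summing over $\theta\in\pi\mathbb Z$ gives $|\operatorname{Im}Z(F')|\le\mathfrak m(J)$.

Next integrate over $\mathbb R\setminus(-\pi,0)$. An HN factor of $F'$ of phase $\psi$ contributes its mass times $1-\cos\min(|\psi|,\pi)$, which is at least $1-\cos\psi$. Therefore
$$0\le\mathfrak m(F')-\operatorname{Re}Z(F')\le2\,\mathfrak m(J).\qquad∎$$

**Lemma 4.2.** *For every torsion object $F$,*
$$\sum_z\dim\operatorname{Ext}^*_\mu(Q_z,F)\le C\,\mathfrak m(F).$$

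*Proof.* We have $\bigoplus_zQ_z=I(Q)$, where $Q$ is the sum of the pushforwards of $\bigoplus_iP_i$ from the components of $\mathcal Y_0$. So the left side equals $\dim\operatorname{Ext}^*(Q,UF)$.

By (S2), it suffices to bound $\dim\operatorname{Ext}^*(Q,i_*F_0)$, where $i:\mathcal Y_0\to\mathcal Y$ is the inclusion and $F_0$ is semistable with phase in $(0,\pi]$. The group $\operatorname{Ext}^k(Q,i_*F_0)$ is dual to $\operatorname{Ext}^{n+1-k}(i_*F_0,Q\otimes\omega_{\mathcal Y/R})$. Comparing phases in these two groups shows that they vanish for $k$ outside a fixed finite range.

Each remaining group is $\operatorname{Hom}(i^*Q,F_0[k])$. The complex $i^*Q$ is perfect because $\mathcal Y$ is regular, so (6) applies. ∎

An *$\ell$-step complex* is an object with a filtration whose cones have the form in Lemma 2.1(b). Its *terms* are the objects $W_{\alpha,z}\otimes Q_{\alpha,z}$.

**Lemma 4.3.** *Let $F$ be an $\ell$-step complex and $\mathcal B$ a set of sites. There is an exact triangle $F'\to F\to F''$ of $\ell$-step complexes, where $F'$ has the terms with $\operatorname{dist}(z,\mathcal B)\le(\ell-\alpha)c_0$ and $F''$ has the other terms.*

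*Proof.* Suppose $F'_{\alpha-1}\to F_{\alpha-1}\to F''_{\alpha-1}$ has been constructed. Split the next cone as $G_\alpha=G'_\alpha\oplus G''_\alpha$ according to the stated rule.

The terms of $F''_{\alpha-1}$ lie at distance greater than $(\ell-\alpha+1)c_0$ from $\mathcal B$. So they lie at distance greater than $c_0$ from the terms of $G'_\alpha$. By Lemma 2.1(a), the composite $G'_\alpha[-1]\to F_{\alpha-1}\to F''_{\alpha-1}$ vanishes. Hence the first map lifts to $F'_{\alpha-1}$.

Let $F'_\alpha$ be the cone of this lift. The $3\times3$ lemma gives a triangle $F'_\alpha\to F_\alpha\to F''_\alpha$ in which $F''_\alpha$ is an extension of $G''_\alpha$ by $F''_{\alpha-1}$. ∎

Let $\mathcal E$ be a model. The filtration of Lemma 2.1 gives a decomposition
$$e(\mathcal E)=\sum_ze_z,\qquad e_z=\sum_i\chi(W_{(j,i),z})\,\big[P_i\langle m\rangle\otimes L_j^{-1}\big],$$
where $z=(v,m)$ and $v$ has colour $j$. Put $T_z=\Phi(e_z)$. By equivariance of $\Phi$, this chain lies within bounded distance of $z$, and its mass satisfies
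$$\mathbf M(T_z)\le C\,w(z).\tag{9}$$
For a set of sites $\mathcal B$, put
$$e_{\mathcal B}=\sum_{z\in\mathcal B}e_z,\qquad T_{\mathcal B}=\sum_{z\in\mathcal B}T_z,\qquad V(\mathcal B)=\sum_{z\in\mathcal B}V_{\mathcal E}(z).$$
Fix a sufficiently large $c=c(n)$. Let $\partial\mathcal B$ be the set of sites within distance $c$ of both $\mathcal B$ and its complement $\mathcal B^c$ in the set of sites.

**Proposition 4.4.** *Let $\mathcal E$ be a semistable model of phase $\phi$. For every set of sites $\mathcal B$,*
$$\mathbf M(\partial T_{\mathcal B})\le C\,V(\partial\mathcal B),\tag{10}$$
$$\Big|\operatorname{Im}\int_{T_{\mathcal B}}e^{-i\phi}\Omega'\Big|\le C\,V(\partial\mathcal B),\tag{11}$$
$$\operatorname{Re}\int_{T_{\mathcal B}}e^{-i\phi}\Omega'\ge C^{-1}V(\mathcal B)-C\,V(\partial\mathcal B).\tag{12}$$

*Proof.* **Step 1: an approximate summand.** Apply Lemma 4.3 to $F=\mathcal E/s$ and $\mathcal B$, obtaining $F'\to F\to F''$. All terms of $F''$ lie in $\mathcal B^c$.

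Apply the lemma again to $F'$ and the $c_0$-neighbourhood of $\mathcal B^c$, obtaining $J\to F'\to J'$. All terms of $J'$ lie at distance greater than $c_0$ from $\mathcal B^c$. So $\operatorname{Hom}(F''[-1],J')=0$, and the connecting map $F''[-1]\to F'$ factors through $J$.

The terms of $J$ lie within $\ell c_0$ of both $\mathcal B$ and $\mathcal B^c$. The objects $UQ_{\alpha,z}$ belong to a fixed finite list. Subadditivity of mass and (5) therefore give $\mathfrak m(J)\le CV(\partial\mathcal B)$. By Lemma 4.1,
$$\big|e^{-i\phi}Z(F')-\mathfrak m(F')\big|\le C\,V(\partial\mathcal B).\tag{13}$$

**Step 2: its mass controls $V(\mathcal B)$.** For $z\in\mathcal B\setminus\partial\mathcal B$ we have $\operatorname{Ext}^*_\mu(Q_z,F'')=0$. So (3) gives $\dim\operatorname{Ext}^*_\mu(Q_z,F')=2V_{\mathcal E}(z)$. By Lemma 4.2,
$$V(\mathcal B)\le C\,\mathfrak m(F')+V(\partial\mathcal B).\tag{14}$$

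**Step 3: the boundary.** Choose a basis of the free $\mathbb Z[G]$-module $\mathcal K_{n-1}$. Its translates give a basis of $\mathcal K_{n-1}/(\Gamma\times M)$, with each element located at a site, and hence an $\ell^1$-norm. The operator $\partial$ is $G$-equivariant, so it has bounded coefficients and bounded range.

Since $\partial e_{\mathcal B}=-\partial e_{\mathcal B^c}$, this element is supported within bounded distance of both $\mathcal B$ and $\mathcal B^c$. For $c$ large enough, (5) gives
$$\|\partial e_{\mathcal B}\|_1\le C\,V(\partial\mathcal B).\tag{15}$$
As $\partial T_{\mathcal B}=\Phi(\partial e_{\mathcal B})$, this proves (10).

**Step 4: the central charge is a period.** Put $\zeta=\sum_k\lambda_k\chi_{kH_0-B_0}$, a homomorphism $\mathcal K_n/G\to\mathbb C$. By (8), $\zeta(e_z)$ is the total central charge of the terms of $F$ at $z$. The complex $F'$ contains all terms in $\mathcal B$, and its other terms lie within $\ell c_0$ of $\mathcal B$. Thus
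$$|Z(F')-\zeta(e_{\mathcal B})|\le C\,V(\partial\mathcal B).$$

By Proposition 2.4, the homomorphism $e\mapsto\zeta(e)-\int_{\Phi(e)}\Omega'$ vanishes on the cycles of $\mathcal K_n/G$. So it equals $\beta\circ\partial$ for a fixed homomorphism $\beta:\mathcal K_{n-1}/G\to\mathbb C$. With (15), we get
$$\Big|Z(F')-\int_{T_{\mathcal B}}\Omega'\Big|\le C\,V(\partial\mathcal B).$$
Combining this with (13) and (14) proves (11) and (12). ∎

## 5. The scaling limit

We use the compactness theorem and the isoperimetric inequality for integral currents [Fe, §4.2].

**Theorem 5.1.** *Let $\sigma$ be admissible with form $\Omega$, and let $E$ be $\sigma$-semistable of phase $\phi$. For a sequence $N\to\infty$, let $\mathcal E_N$ be a semistable model of $E$ on the $N$th refinement. Then the cycles $CC(\mathcal E_N)$ have bounded mass in $X$. Along any subsequence on which they converge, the limit $T$ is an $\Omega$-special integral cycle of phase $\phi$ and class $[E]$. Along that subsequence, $\Sigma(\mathcal E_N)\to\operatorname{spt}T$ in the Hausdorff metric.*

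*Proof.* Give $X$ the metric of the initial grid, so that one unit of the $N$th grid has length $1/N$. Put
$$T_N=CC(\mathcal E_N),\qquad\nu_N=N^{-n}\sum_zV_{\mathcal E_N}(z)\,\delta_z.$$
Constants may now depend on the initial grid, but not on $N$. On the $N$th grid, $\Omega'$ is a fixed positive multiple of $N^n\Omega$. So (11) and (12) become
$$\Big|\operatorname{Im}\int_{T_{\mathcal B}}e^{-i\phi}\Omega\Big|\le C\nu_N(\partial\mathcal B),\qquad \operatorname{Re}\int_{T_{\mathcal B}}e^{-i\phi}\Omega\ge C^{-1}\nu_N(\mathcal B)-C\nu_N(\partial\mathcal B).\tag{16}$$

**Mass bound.** Take $\mathcal B$ to be the set of all sites, so that $\partial\mathcal B=\emptyset$. By Corollary 2.5, $\nu_N(X)\le C|Z_\sigma(E)|$. By (5) and (9), $\mathbf M(T_N)\le C\nu_N(X)$.

Pass to a subsequence with $T_N\to T$ and $\nu_N\to\nu$. Then $T$ is an integral cycle of class $[E]$. The local estimates (5) and (9) also give $\|T\|\le C\nu$.

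Each $T_N$ vanishes on forms $\omega\wedge\eta$, with $\eta$ any smooth $(n-2)$-form. So does $T$. Since $T$ is rectifiable, almost all of its tangent planes are Lagrangian.

**The equation.** Let $f\ge0$ be a smooth function on $X$, and let $\mathcal B_t$ be the set of sites where $f>t$. Each $T_z$ lies within $O(1/N)$ of $z$, and the sum of their masses is bounded. Therefore
$$T_N(f\Omega)=\sum_zf(z)\int_{T_z}\Omega+O(1/N)=\int_0^\infty\Big(\int_{T_{\mathcal B_t}}\Omega\Big)dt+O(1/N).$$
A given site lies in $\partial\mathcal B_t$ only for $t$ in an interval of length at most $2c\operatorname{Lip}(f)/N$. Hence
$$\int_0^\infty\nu_N(\partial\mathcal B_t)\,dt=O(1/N).$$
Integrate (16) over $t$ and let $N\to\infty$. This gives
$$\operatorname{Im}T(fe^{-i\phi}\Omega)=0,\qquad\operatorname{Re}T(fe^{-i\phi}\Omega)\ge C^{-1}\int f\,d\nu\ge C^{-2}\int f\,d\|T\|.$$
Since $f\geq 0$ is arbitrary, $e^{-i\phi}\Omega$ is real and positive on almost every oriented tangent plane of $T$. So $T$ is $\Omega$-special. The same inequalities show that $\nu$ and $\|T\|$ are comparable, so $\operatorname{spt}\nu=\operatorname{spt}T$.

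**Convergence of supports.** Every point of $\operatorname{spt}\nu$ is a limit of points of $\Sigma(\mathcal E_N)$. For the converse we prove a lower density bound.

Work in the coordinates of the $N$th grid, and fix $z_0\in\Sigma(\mathcal E_N)$. Let $\mathcal B(r)$ be the set of sites at distance at most $r$ from $z_0$, and put $V_r=V(\mathcal B(r))$. There is a fixed $\epsilon>0$ such that, for large $N$ and $c\le r\le\epsilon N$, the chain $T_{\mathcal B(r)}$ lies in an embedded Euclidean ball.

The integer $\delta=V_{r+c}-V_{r-c}$ bounds $V(\partial\mathcal B(r))$. By (10) and the isoperimetric inequality, $\partial T_{\mathcal B(r)}$ bounds a chain in $\mathbb R^{2n}$ of mass at most $C\delta^{n/(n-1)}$. Since $\Omega'$ is closed, (12) gives
$$V_{r-c}\le V_r\le C\big(\delta^{n/(n-1)}+\delta\big)\le 2C\,\delta^{n/(n-1)}.$$
Thus $V_{r+c}\ge V_{r-c}+C^{-1}V_{r-c}^{(n-1)/n}$. Since $V_{r-c}\ge1$, it follows that $V_{r+c}^{1/n}\ge V_{r-c}^{1/n}+C^{-1}$, after enlarging $C$. Iterating gives $V_r\ge C^{-1}r^n$ for $r\le\epsilon N$.

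In the fixed metric on $X$, every ball of radius $r\le\epsilon$ centred on $\Sigma(\mathcal E_N)$ therefore has $\nu_N$-measure at least $C^{-1}r^n$. So every accumulation point of the sets $\Sigma(\mathcal E_N)$ lies in $\operatorname{spt}\nu$. The limit set $\operatorname{spt}T$ does not depend on the further subsequence used to make $\nu_N$ converge. ∎

## 6. Proofs of Theorem A and Corollary B

Fix $\tau$. By Lemma 3.5, choose admissible stability conditions $\sigma_k$ with forms $\Omega_k\to\Omega_\tau$. From now on, use the Kähler metric of $\tau$.

The modulus of $\Omega_\tau$ equals $\sqrt{\det H}$ on every unit Lagrangian $n$-vector. So there is a constant $C_1$ such that, for all large $k$, every $\Omega_k$-special cycle $T$ of phase $\phi$ satisfies the inequality of measures
$$\|T\|\le C_1\;T\llcorner(e^{-i\phi}\Omega_k).\tag{17}$$
Unlike the constants of §4, the constant $C_1$ does not depend on $k$.

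**The stability condition $\sigma_\tau$.** Fix a norm on $H_n(X,\mathbb R)$. If $E$ is $\sigma_k$-semistable, then Theorem 5.1 and (17) give
$$\|[E]\|\le C\,|Z_{\sigma_k}(E)|,$$
with $C$ independent of $k$ and $E$. So the $\sigma_k$ satisfy the support property uniformly on the lattice of mirror classes.

By Bridgeland's deformation theorem [Br, Theorem 7.1], [Ba], for large $k$ we can deform $\sigma_k$ to a stability condition $\sigma'_k$ with central charge $Z_\tau$. The distance from $\sigma_k$ to $\sigma'_k$ tends to zero. The $\sigma_k'$-phase of skyscraper sheaves lies in $2\pi\mathbb Z$ and is close to $0$, so it equals $0$.

By Theorem 3.2, all the $\sigma'_k$ coincide. This proves the existence and uniqueness of $\sigma_\tau$, and shows that $\sigma_k\to\sigma_\tau$.

**The cycles $T_E$.** Fix one nonprincipal ultrafilter on $\mathbb N$, to be used for all objects. Limits along it exist for integral cycles of bounded mass and for compact subsets of $X$.

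Let $E$ be $\sigma_\tau$-stable of phase $\phi$, and fix a form of $E$ over some $\mathbb C((q^{1/d}))$. Stability is an open condition [BM, Proposition 3.3]. So for large $k$, the object $E$ is $\sigma_k$-stable, with phases $\phi_k\to\phi$.

For large $j$, choose a semistable model $\mathcal E_{k,j}$ of this form on the $(j!)$th refinement of the grid of $\sigma_k$. Taking limits along the ultrafilter, define
$$T_{E,k}=\lim_jCC(\mathcal E_{k,j}),\qquad T_E=\lim_kT_{E,k}.$$
By Theorem 5.1, $T_{E,k}$ is $\Omega_k$-special of phase $\phi_k$ and class $[E]$, and
$$\operatorname{spt}T_{E,k}=\lim_j\Sigma(\mathcal E_{k,j}).\tag{18}$$
By (17), the masses of the $T_{E,k}$ are bounded. So $T_E$ exists and is an integral Lagrangian cycle of class $[E]$. Passing to the limit in (17) gives
$$\|T_E\|\le\lim_k\|T_{E,k}\|\le C_1\;T_E\llcorner(e^{-i\phi}\Omega_\tau),\tag{19}$$
where the last term is a real positive measure. Hence $T_E$ is special Lagrangian of phase $\phi$. This proves part 1.

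The supports also converge. For $x\in\operatorname{spt}T_{E,k}$, let $f(r)$ be the mass of $T_{E,k}$ in the ball of radius $r$ about $x$. By (17), slicing and the isoperimetric inequality,
$$f(r)\le C\,f'(r)^{n/(n-1)}$$
for almost every small $r$, uniformly in $k$. Therefore $f(r)\ge C^{-1}r^n$. Together with (19), this gives
$$\operatorname{spt}T_E=\lim_k\operatorname{spt}T_{E,k}.\tag{20}$$

**Part 2.** Let $\mathcal E',\mathcal E''$ be models on one grid. Consider an extension of their generic fibres, defined over $\mathbb C((s))$. Multiplying its class by a high power of $s$ does not change the middle object. After doing so, the class extends to a morphism $\mathcal E''\to\mathcal E'[1]$ that is divisible by $s$.

The resulting extension $\mathcal E$ is a model of the middle object. Since $s$ acts as zero on each $Q_z$, we have $V_{\mathcal E}=V_{\mathcal E'}+V_{\mathcal E''}$. Hence
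$$CC(\mathcal E)=CC(\mathcal E')+CC(\mathcal E''),\qquad\Sigma(\mathcal E)=\Sigma(\mathcal E')\cup\Sigma(\mathcal E'').$$

Now let $E$ be any nonzero object. Its filtration by stable factors is defined over a finite extension of $\mathbb C((q))$. So are the isomorphisms of those factors with their chosen forms. For large $k$ and $j$, the chosen models of the $E_i$ can therefore be assembled into a model of $E$.

By (18) and (20), a diagonal choice of $k$ and $j$ gives both convergences in part 2. We can take $j$ so large that the mesh tends to zero.

**Part 3.** Suppose $\operatorname{Ext}^*(E,F)\ne0$. The models $\mathcal E_{k,j}$ and $\mathcal F_{k,j}$ live on the same grid. By Corollary 2.2, their microsupports come within $c_0$ grid units of each other. By (18), the supports of $T_{E,k}$ and $T_{F,k}$ meet. By (20), so do the supports of $T_E$ and $T_F$. This completes the proof of Theorem A. ∎

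**Proof of Corollary B.** Let $E$ be semistable of phase $\phi$, and let $T$ be the sum of the cycles of its Jordan–Hölder factors. This cycle has class $[E]$ and is calibrated by $\operatorname{Re}(e^{-i\phi}\Omega_\tau)/\sqrt{\det H}$, which gives (a). Integrating $\eta$ over $T$ gives (b).

For (c), take a nonsplit extension $E_1\to E\to E_2$. Its HN phases lie in $[\phi_1,\phi_2]$. If $\phi_2$ occurred, some stable object $F$ of phase $\phi_2$ would map nontrivially to $E$. Since $\operatorname{Hom}(F,E_1)=0$, the composite $F\to E_2$ would be nonzero, hence an isomorphism. The extension would then split. Dually, $\phi_1$ does not occur. Apply Theorem A to the stable factors of $E$. ∎
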